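\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Planar aggregation patches: exponential bounds and collapse onto a tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the boundary of a planar aggregation patch of class $C^{1+\gamma}$ loses regularity at most exponentially fast. Exponential growth does occur, and the known bound was doubly exponential. We also prove that every simply connected patch of this class collapses onto a dendrite of upper Minkowski dimension at most $\sqrt2$. Both results come from a monotonicity formula along particle trajectories.
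\end{abstract}

\section{Introduction}\label{intro}

Given a bounded domain $D_0\subset\R^2=\C$ and an odd kernel $k$, homogeneous of degree $-1$ and of class $C^2$ away from the origin, consider the patch problem
\begin{equation}\label{keq}
\begin{aligned}
\partial_t\omega+v\cdot\nabla\omega&=0,\\
v(\cdot,t)&=k\star\omega(\cdot,t),\\
\omega(\cdot,0)&=\chi_{D_0}.
\end{aligned}
\end{equation}
Set $N(z)=\frac1{2\pi}\log|z|$. For $k=\nabla^\perp N$ this is the Euler equation, and Chemin \cite{Ch} and Bertozzi and Constantin \cite{BC} showed that a boundary of class $C^{1+\gamma}$, $0<\gamma<1$, stays in that class forever. The same was proved for $k=-\nabla N$ by Bertozzi, Garnett, Laurent and Verdera \cite{BGLV}, and for all $k$ by Cantero, Mateu, Orobitg and Verdera \cite{CMOV} and by Verdera \cite{V}. The method of \cite{BC,BGLV,CMOV,V} combines an a priori estimate in terms of $\|\nabla v\|_\infty$ with a logarithmic inequality, and it bounds the $C^{1+\gamma}$ norm of the boundary by $\exp(C\exp(C|t|))$. For the Euler equation growth of this size is real. It occurs for patches in a disc \cite{KL}, and for smooth vorticities in a disc \cite{KS} and in the plane \cite{CZ}.

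From now on $k=-\nabla N$. Let $X(\alpha,t)$ be the flow,
$$
\frac{d}{dt}X(\alpha,t)=v(X(\alpha,t),t),\qquad X(\alpha,0)=\alpha .
$$
We take the following from Bertozzi, Laurent and L\'eger \cite{BLL} (see also \cite[Section 1]{BGLV}). For each bounded open set $D_0$, equation \eqref{keq} has a unique weak solution, defined for all $t\in\R$. It is the characteristic function of $D_t=X(D_0,t)$. The mapping $X(\cdot,t)$ is a homeomorphism of the plane which multiplies area by $e^{-t}$ on $D_0$ and preserves area on the complement of $D_0$.

In the time variable $s=1-e^{-t}$ the density $\rho=(1-s)^{-1}\chi_{D_t}$ solves the aggregation equation $\partial_s\rho=\operatorname{div}(\rho\,\nabla N\star\rho)$, and $t=\infty$ is its blow-up time. Since $|v|\le|D_t|^{1/2}=|D_0|^{1/2}e^{-t/2}$, the flow has a continuous limit $X_\infty$ as $t\to\infty$, and
\begin{equation}\label{tail}
|X(\alpha,t)-X_\infty(\alpha)|\le 2|D_0|^{1/2}e^{-t/2},\qquad \alpha\in\C,\ t\in\R .
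\end{equation}
Thus $\overline{D_t}$ converges in the Hausdorff metric to the compact set
$$
K=X_\infty(\overline{D_0}),
$$
called the skeleton. A disc collapses to a point and an ellipse to a segment. In the simulations of \cite{BLL} other patches collapse to branched sets of codimension one, and the problem is to describe $K$ in general. Hmidi and Li \cite{HL} solved it for small graphs which are symmetric about a line, where $K$ is a union of segments. Cantero and Orobitg \cite{CO} studied the analogue on the real line. For a recent account see Cantero and Maga\~na \cite{CM}, who show that $C^2$ boundaries also persist. A doubly exponential bound cannot compete with the rate in \eqref{tail}. It leaves open that different parts of the boundary meet at the blow-up time, and that $K$ has dimension two.

We settle both points, and we show that the doubly exponential rate is never reached. Let $X'$ be the derivative of $X(\cdot,t)$ with respect to arc length on $\partial D_0$, and let $n$ be the exterior unit normal to $\partial D_t$. Write $\|f\|_{\gamma,E}$ for the H\"older seminorm of order $\gamma$ of $f$ on $E$, and set
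$$
b(t)=\inf\left\{\frac{|X(\alpha,t)-X(\beta,t)|}{|\alpha-\beta|}:\ \alpha,\beta\in\partial D_0,\ \alpha\ne\beta\right\}.
$$

\begin{theorem}\label{T1}
Let $D_0$ be a bounded domain of class $C^{1+\gamma}$, $0<\gamma<1$. There are constants $\kappa=\kappa(\gamma)$ and $C_0=C_0(\gamma,D_0)$ such that
$$
\|n\|_{\gamma,\partial D_t}+\|X'\|_{\infty,\partial D_0}+\|X'\|_{\gamma,\partial D_0}+\frac1{b(t)}\le C_0\,e^{\kappa|t|},\qquad t\in\R .
$$
\end{theorem}

For the aggregation equation this says that the boundary degenerates at most like a power of $1-s$. Apart from the value of $\kappa$ the bound is optimal: the minor axis of a non-circular ellipse decays like $e^{-t}$, so that $\|n\|_{\gamma,\partial D_t}$ and $1/b(t)$ grow exponentially.

Recall that a dendrite is a locally connected continuum which contains no simple closed curve. We count a point as a dendrite.

\begin{theorem}\label{T2}
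Let $D_0$ be a bounded open set whose boundary has zero area.
\begin{enumerate}
\item[(a)] $X_\infty$ is an area preserving $C^\infty$ diffeomorphism of $\C\setminus\overline{D_0}$ onto $\C\setminus K$. The set $K$ equals $X_\infty(\partial D_0)$ and has zero area. If $D_0$ is a Jordan domain, then $K$ is a dendrite.
\item[(b)] If $D_0$ is a domain of class $C^{1+\gamma}$, then $X_\infty$ is H\"older continuous on $\partial D_0$ and
$$
|\{x\in\C:\dist(x,K)<\varepsilon\}|\le C_0\,\varepsilon^{2-\sqrt2},\qquad 0<\varepsilon<1 .
$$
In particular, the upper Minkowski dimension of $K$ is at most $\sqrt2$.
\end{enumerate}
\end{theorem}

Part (a) shows that the tree-like shape seen in \cite{BLL} is the general one. No exterior particle is captured by the skeleton, no bay is closed off, and each hole survives with its area intact. Part (b) falls short of the dimension one suggested by the simulations, and that value remains open. Our arguments are specific to the plane and to the kernel $-\nabla N$.

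Let us describe the proof. The main tool, in Section \ref{mono}, is that
$$
\Phi(x,t)=\frac1{2\pi}\int_{D_t}\frac{dy}{|y-x|^2}
$$
decreases along every exterior trajectory, at a rate at least $|\nabla v|^2$. The function $e^{-2\Phi}$ is the diagonal of the exponential transform of $D_t$, studied in \cite{GP} for other purposes. To find the derivative of $\Phi$ we symmetrize a product of Cauchy kernels, a device that goes back to Melnikov and Verdera \cite{MV}. The resulting kernel changes sign. However, after slicing by straight lines, the contribution of each line has the right sign.

This controls $\nabla v$ along one trajectory at a time, and not in the supremum norm. In Section \ref{apri} we therefore prove an a priori estimate which involves a single boundary trajectory. The quantity estimated is the jet constant of \cite[Lemma 1]{V}, frozen at one point and treated as a two point function in the spirit of \cite{A}. In Section \ref{log} we let the exterior trajectory approach the boundary. We obtain a logarithmic inequality for the \emph{square} of $\nabla v$, and this square is what removes one exponential. Theorem \ref{T1} is proved in Section \ref{end} and Theorem \ref{T2} in Section \ref{skel}.

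Constants denoted by $C$ or $c$ depend at most on $\gamma$. Constants denoted by $C_0$ or $c_0$ may also depend on $D_0$.

\section{The monotonicity formula}\label{mono}

In this section $D_0$ is any bounded open set. Put $\Omega_t=\C\setminus\overline{D_t}$. In complex notation
$$
\overline{v(x,t)}=\frac1{2\pi}\int_{D_t}\frac{dy}{y-x},
$$
where $dy$ is area. Hence $\overline v$ is holomorphic in $\Omega_t$, with derivative
$$
S(x,t)=\frac1{2\pi}\int_{D_t}\frac{dy}{(y-x)^2}.
$$
In $\Omega_t$ the differential of $v$ is $h\mapsto\overline{Sh}$, and its operator norm is $|S|$. Note that
\begin{equation}\label{crude}
|S(x,t)|\le\Phi(x,t)\le\log\Big(1+\frac{\diam D_t}{\dist(x,D_t)}\Big),\qquad x\in\Omega_t .
\end{equation}

We begin with an inequality in one variable.

\begin{lemma}\label{L1}
For each measurable set $E\subset(0,\pi)$,
$$
J(E):=2\int_E\sin^2\theta\,d\theta-\int_E\int_E\sin2|\theta-\theta'|\,d\theta\,d\theta'\ \ge0 .
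$$
\end{lemma}

\begin{proof}
Let $I=(0,\pi/2)$, $E_1=E\cap I$ and $E_2=(\pi-E)\cap I$. For $j=1,2$ set
$$
c_j=\int_{E_j}\cos2\theta\,d\theta,\qquad s_j=\int_{E_j}\sin2\theta\,d\theta\in[0,1],
$$
and
$$
P_j=\int_{E_j}\sin^2\theta\,d\theta-\iint_{\theta,\theta'\in E_j,\ \theta'<\theta}\sin2(\theta-\theta')\,d\theta\,d\theta' .
$$
If $\theta,\theta'\in I$, then $\sin2|\theta-(\pi-\theta')|=-\sin2(\theta+\theta')$. Splitting $E$ at $\pi/2$ we get
$$
J(E)=2(P_1+s_2c_1)+2(P_2+s_1c_2).
$$
The function $\sin2(\theta-\theta')$ is positive for $0<\theta'<\theta<\pi/2$, and
$$
\int_0^\theta\sin2(\theta-\theta')\,d\theta'=\sin^2\theta,\qquad \int_{\theta'}^{\pi/2}\sin2(\theta-\theta')\,d\theta=\cos^2\theta' .
$$
So the double integral in $P_j$ is at most $\int_{E_j}\sin^2\theta\,d\theta$ and also at most $\int_{E_j}\cos^2\theta\,d\theta$. That is, $P_j\ge0$ and $P_j+c_j\ge0$. Therefore $P_j+sc_j\ge0$ for every $s\in[0,1]$, and $J(E)\ge0$.
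\end{proof}

For $p>0$ and $0\le\psi<2\pi$, the points
\begin{equation}\label{line}
y(\theta)=\frac p{\sin\theta}\,e^{i(\psi+\theta)}=e^{i\psi}(p\cot\theta+ip),\qquad 0<\theta<\pi,
\end{equation}
describe a line at distance $p$ from the origin. Each line which misses the origin is obtained exactly once.

\begin{lemma}\label{L2}
Let $\alpha\in\Omega_0$, $x(t)=X(\alpha,t)$ and $E_{p,\psi}=\{\theta: x(t)+y(\theta)\in D_t\}$. Then
$$
\frac d{dt}\Phi(x(t),t)=-|S(x(t),t)|^2-\frac1{2\pi^2}\int_0^{2\pi}\!\!\int_0^\infty J(E_{p,\psi})\,\frac{dp}p\,d\psi .
$$
Consequently, for $t_1<t_2$,
\begin{equation}\label{mon}
\int_{t_1}^{t_2}|S(x(t),t)|^2\,dt\le\Phi(x(t_1),t_1)-\Phi(x(t_2),t_2).
\end{equation}
\end{lemma}

\begin{proof}
We have
$$
\Phi(x(t),t)=\frac{e^{-t}}{2\pi}\int_{D_0}\frac{d\beta}{|X(\beta,t)-X(\alpha,t)|^2}.
$$
The denominator is bounded below locally in $t$, so we may differentiate under the integral sign. Fix $t$, write $D=D_t$ and translate so that $x(t)=0$. Since
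$$
\overline{v(y)}-\overline{v(0)}=\frac1{2\pi}\int_D\frac{y}{z(z-y)}\,dz,
$$
we obtain
$$
\frac{d\Phi}{dt}+\Phi=-\frac1\pi\int_D\frac{y\cdot(v(y)-v(0))}{|y|^4}\,dy=\frac1{2\pi^2}\re\int_D\int_D\frac{dy\,dz}{\overline y^{\,2}z\,(y-z)} .
$$
On the other hand $|S|^2=\frac1{4\pi^2}\re\int_D\int_D\overline y^{\,-2}z^{-2}\,dy\,dz$. Adding,
$$
\frac{d\Phi}{dt}+\Phi+|S|^2=\frac1{4\pi^2}\re\int_D\int_D\frac1{\overline y^{\,2}z^2}\;\frac{y+z}{y-z}\,dy\,dz .
$$
Exchanging $y$ and $z$ conjugates the first factor of the integrand and changes the sign of the second. Hence the real part of the product may be replaced by minus the product of the imaginary parts. If $\phi=\arg(y/z)\in(-\pi,\pi]$, then
$$
\im\frac1{\overline y^{\,2}z^2}=\frac{\sin2\phi}{|y|^2|z|^2},\qquad \im\frac{y+z}{y-z}=-\frac{2|y||z|\sin\phi}{|y-z|^2},
$$
and so
\begin{equation}\label{sym}
\frac{d\Phi}{dt}+\Phi+|S|^2=\frac1{2\pi^2}\int_D\int_D\frac{\sin2\phi\,\sin\phi}{|y||z||y-z|^2}\,dy\,dz .
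\end{equation}
The last integrand is bounded on $D\times D$, because $|y-z|\ge|y||\sin\phi|$.

Now we integrate over the line through $y$ and $z$. The classical formula for pairs of points \cite[Chapter 4]{Sa} reads $dy\,dz=|y-z|\,du\,du'\,dp\,d\psi$, where $u$ and $u'$ are the arc length coordinates of $y$ and $z$ on that line. Let $y=y(\theta)$ and $z=y(\theta')$ as in \eqref{line}. Then
$$
du=\frac{|y|^2}p\,d\theta,\qquad du'=\frac{|z|^2}p\,d\theta',\qquad |\phi|=|\theta-\theta'|,\qquad p\,|y-z|=|y||z|\sin|\phi| ,
$$
the last identity expressing in two ways the area of the triangle $0,y,z$. Thus the right hand side of \eqref{sym} is
$$
\frac1{2\pi^2}\int_0^{2\pi}\!\!\int_0^\infty\Big(\int_{E_{p,\psi}}\int_{E_{p,\psi}}\sin2|\theta-\theta'|\,d\theta\,d\theta'\Big)\frac{dp}p\,d\psi .
$$
For fixed $\theta$, the mapping $(p,\psi)\mapsto y(\theta)$ takes $p^{-1}dp\,d\psi$ to $|y|^{-2}dy$. Since $2\int_0^\pi\sin^2\theta\,d\theta=\pi$, this gives
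$$
\Phi=\frac1{2\pi^2}\int_0^{2\pi}\!\!\int_0^\infty\Big(2\int_{E_{p,\psi}}\sin^2\theta\,d\theta\Big)\frac{dp}p\,d\psi .
$$
Subtracting we get the identity in the statement, and \eqref{mon} follows from Lemma \ref{L1}.
\end{proof}

\section{The a priori estimate}\label{apri}

In this section and the next two, $D_0$ is a domain of class $C^{1+\gamma}$. We use the known theory only in qualitative form. By \cite{BGLV,V}, each $D_t$ is of class $C^{1+\gamma}$, the restriction of $X(\cdot,t)$ to $\partial D_0$ is bilipschitz and is a $C^1$ function of $t$ with values in $C^{1+\gamma}$, and $v(\cdot,t)$ is Lipschitz. The bounds are locally uniform in $t$. By the Main Lemma of \cite{MOV}, $S(\cdot,t)$ extends continuously to $\overline{\Omega_t}$. We denote the extension again by $S$.

Fix a time and drop it from the notation. For $x\in\partial D$ set
$$
M(x)=\sup_{y\in\partial D,\ y\ne x}\frac{|(y-x)\cdot n(x)|}{|y-x|^{1+\gamma}},\qquad r(x)=(8M(x))^{-1/\gamma}.
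$$
By \cite[Lemma 1]{V}, $M(x)\le C\|n\|_{\gamma,\partial D}$. Thus $M$ is bounded locally uniformly in time.

Choose coordinates with $x=0$ and $n(x)=i$, and write $z=z_1+iz_2$, $M=M(x)$ and $r=r(x)$. The two sets
$$
U_\pm=\{z:\pm z_2>M|z|^{1+\gamma}\}
$$
are connected and do not meet $\partial D$. They contain the points $\pm i\varepsilon$ for small $\varepsilon>0$. Hence
\begin{equation}\label{petals}
U_+\subset\Omega,\qquad U_-\subset D .
\end{equation}
In particular $r\le\diam D$. Let $H=\{z_2<0\}$. By \eqref{petals} the function $g=\chi_D-\chi_H$ is supported in
$$
\Gamma=\{z:|z_2|\le M|z|^{1+\gamma}\}.
$$
The angular measure of $\Gamma$ on the circle $|z|=\varrho$ is at most $2\pi M\varrho^\gamma$. Therefore, for $\ell>0$,
\begin{equation}\label{int}
\int_{\Gamma\cap B(0,\ell)}\frac{dz}{|z|^2}+\int_\Gamma\frac{\ell\,dz}{|z|^2(|z|+\ell)}\le CM\ell^\gamma .
\end{equation}
We shall also use the truncated cone
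$$
\mathcal C(x)=\{w: 0<|w|\le r/2,\ w_2\ge|w|/2\}\subset U_+ .
$$
Since $|z_2|\le|z|/8$ on $\Gamma\cap B(0,r)$, we have
\begin{equation}\label{cone}
|z-w|\ge c\,(|z|+|w|),\qquad z\in\Gamma,\ w\in\mathcal C(x).
\end{equation}

\begin{lemma}\label{L3}
In these coordinates let $Q(y)=v(y)-v(0)-\overline{S(0)y}$. For $y\in\partial D$,
\begin{equation}\label{taylor}
|Q(y)|\le C|y|\,(1+M|y|^\gamma),\qquad |Q(y)\cdot n(x)|\le CM|y|^{1+\gamma}.
\end{equation}
For $w\in\mathcal C(x)$,
\begin{equation}\label{Scone}
|S(w)-S(0)|\le CM|w|^\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Let $w=i\varepsilon\in\mathcal C(x)$ and let $y\ne0$ be any point. Then
$$
\overline{v(y)}-\overline{v(w)}-S(w)(y-w)=\frac1{2\pi}\int_D\frac{(y-w)^2}{(z-w)^2(z-y)}\,dz .
$$
With $H$ in place of $D$, the right hand side can be computed by residues on horizontal lines. It equals $-iy_2^-$, where $y_2^-=\max(-y_2,0)$. By \eqref{int} and \eqref{cone} we may let $\varepsilon\to0$ in the integral against $g$. This gives
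\begin{equation}\label{Q}
\overline{Q(y)}=-iy_2^-+\frac1{2\pi}\int_\Gamma g(z)\,\frac{y^2}{z^2(z-y)}\,dz .
\end{equation}

Let $y\in\partial D$, so that $|y_2|\le M|y|^{1+\gamma}$. By \eqref{int}, the part of the integral outside the annulus $\mathcal A=\{|y|/2<|z|<2|y|\}$ is at most $CM|y|^{1+\gamma}$. On $\mathcal A$ write
$$
\frac{y^2}{z^2(z-y)}=\frac1{z-y}-\frac1z-\frac y{z^2}.
$$
The last two terms contribute at most $CM|y|^{1+\gamma}$, because $|\Gamma\cap\mathcal A|\le CM|y|^{2+\gamma}$. The first term contributes at most $C|y|$, which proves the first inequality in \eqref{taylor}.

For the second inequality only the imaginary part of \eqref{Q} matters. The integral of
$$
\Big|\im\frac1{z-y}\Big|=\frac{|z_2-y_2|}{|z-y|^2}
$$
over any horizontal line is at most $\pi$, and $\Gamma\cap\mathcal A$ lies in the strip $|z_2|\le M(2|y|)^{1+\gamma}$. So the imaginary part of the first term also contributes at most $CM|y|^{1+\gamma}$.

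Finally, differentiate \eqref{Q} at $y=w\in\mathcal C(x)$ to get
$$
S(w)-S(0)=\frac1{2\pi}\int_\Gamma g(z)\,\frac{w(2z-w)}{z^2(z-w)^2}\,dz .
$$
Now \eqref{Scone} follows from \eqref{cone} and \eqref{int}.
\end{proof}

Fix $\alpha\in\partial D_0$ and set
$$
x(t)=X(\alpha,t),\qquad \sigma(t)=|S(x(t),t)|,\qquad \Sigma(t)=\Big|\int_0^t\sigma(t')\,dt'\Big| .
$$
Let $M(t)$ and $r(t)$ be the values of $M$ and $r$ at the point $x(t)\in\partial D_t$.

\begin{lemma}\label{L4}
For all $t\in\R$,
$$
M(t)\le M(0)\exp\big(C|t|+C\Sigma(t)\big).
$$
\end{lemma}

\begin{proof}
Let $A$ be the real linear map $h\mapsto\overline{S(x(t),t)h}$. Since $v(\cdot,t)$ is of class $C^1$ on $\overline{\Omega_t}$,
\begin{equation}\label{tang}
\frac{d}{dt}X'(\alpha,t)=A\,X'(\alpha,t).
\end{equation}
Hence the unit tangent $\tau$ and the normal $n$ at $x(t)$ satisfy $\dot\tau=(A\tau\cdot n)\,n$ and $\dot n=-(A\tau\cdot n)\,\tau$.

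Take $\beta\in\partial D_0$, $\beta\ne\alpha$, and put $h=X(\beta,t)-x(t)$. Then $\dot h=Ah+Q$, with $Q$ as in Lemma \ref{L3}. Thus
$$
\frac d{dt}(h\cdot n)=(Ah+Q)\cdot n-(A\tau\cdot n)(h\cdot\tau)=(An\cdot n)(h\cdot n)+Q\cdot n .
$$
By \eqref{taylor},
$$
\Big|\frac d{dt}(h\cdot n)\Big|\le\sigma\,|h\cdot n|+CM|h|^{1+\gamma}
$$
and
\begin{equation}\label{chord}
\Big|\frac d{dt}\log|h|\Big|\le\sigma+C+CM|h|^\gamma .
\end{equation}
The function $Z=(h\cdot n)/|h|^{1+\gamma}$ satisfies $|Z|\le M$ and $|Z||h|^\gamma\le1$. The last two inequalities then yield
$$
|\dot Z|\le C(1+\sigma)M .
$$
Integrate in time, take the supremum over $\beta$ and apply Gronwall's lemma.
\end{proof}

\section{The logarithmic inequality}\label{log}

The function $\Phi$ is infinite on the boundary. The next lemma identifies its singular part, with the exact coefficient.

\begin{lemma}\label{L5}
Let $x\in\partial D$, $r=r(x)$ and $R=\diam D$. For $0<\varrho\le r/2$,
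\begin{equation}\label{up}
\Phi(x+\varrho\,n(x))\le\frac12\log\frac r\varrho+4\log\frac Rr+C .
\end{equation}
For every $w\in\Omega$ with $|w-x|<r$,
\begin{equation}\label{low}
\Phi(w)\ge\frac12\log\frac r{|w-x|}-C .
\end{equation}
\end{lemma}

\begin{proof}
Use the coordinates of Section \ref{apri}. The set $D$ is covered by $H\cap B(0,r)$, $\Gamma\cap B(0,r)$ and the annulus $r\le|z|\le R$. On the first set $|z-i\varrho|^2\ge|z|^2+\varrho^2$, so it contributes at most $\frac12\log(r/\varrho)+C$ to $\Phi(i\varrho)$. The second contributes at most $C$, by \eqref{cone} and \eqref{int}. On the third $|z-i\varrho|\ge|z|/2$, so it contributes at most $4\log(R/r)$. This is \eqref{up}.

On the circle $|z|=u$ the angular measure of $D$ is at least $\pi-2\pi Mu^\gamma$. Hence
$$
\Phi(w)\ge\int_{|w|}^r\Big(\frac12-Mu^\gamma\Big)\frac{u\,du}{(u+|w|)^2}\ge\frac12\log\frac r{|w|}-C. \qedhere
$$
\end{proof}

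\begin{lemma}\label{L6}
Along each boundary trajectory, and for $t_1<t_2$,
$$
\int_{t_1}^{t_2}\sigma^2\,dt\le\frac12\int_{t_1}^{t_2}\sigma\,dt+\frac12\log\frac{r(t_1)}{r(t_2)}+4\log\frac{\diam D_{t_1}}{r(t_1)}+C .
$$
\end{lemma}

\begin{proof}
For small $\varrho>0$ let $w_\varrho(t)$ be the trajectory which at time $t_1$ is at the exterior point $x(t_1)+\varrho\,n(x(t_1))$. Since $v$ is Lipschitz, $w_\varrho\to x$ uniformly on $[t_1,t_2]$ as $\varrho\to0$. By \eqref{mon}, \eqref{up} and \eqref{low}, for small $\varrho$,
\begin{multline*}
\int_{t_1}^{t_2}|S(w_\varrho(t),t)|^2\,dt\le\frac12\log\frac{|w_\varrho(t_2)-x(t_2)|}\varrho\\
+\frac12\log\frac{r(t_1)}{r(t_2)}+4\log\frac{\diam D_{t_1}}{r(t_1)}+C .
\end{multline*}
The left hand side tends to $\int_{t_1}^{t_2}\sigma^2\,dt$ by dominated convergence. Moreover
$$
\log\frac{|w_\varrho(t_2)-x(t_2)|}\varrho\le\int_{t_1}^{t_2}\frac{|v(w_\varrho(t),t)-v(x(t),t)|}{|w_\varrho(t)-x(t)|}\,dt .
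$$
The integrand is bounded uniformly in $\varrho$ and $t$. For each $t$ its upper limit as $\varrho\to0$ is at most $\sigma(t)$, because $v(\cdot,t)$ is of class $C^1$ on $\overline{\Omega_t}$. Fatou's lemma completes the proof.
\end{proof}

\section{End of the proof of Theorem \ref{T1}}\label{end}

By \eqref{tail} and Lemma \ref{L4},
$$
r(t)\le\diam D_t\le C_0e^{|t|/2},\qquad \log\frac1{r(t)}\le C_0+C|t|+C\Sigma(t).
$$
Apply Lemma \ref{L6} on the interval with endpoints $0$ and $t$. Together with the Cauchy--Schwarz inequality it gives
$$
\Sigma(t)^2\le|t|\,\Big|\int_0^t\sigma^2\,dt'\Big|\le|t|\,\big(C_0+C|t|+C\Sigma(t)\big).
$$
Hence
\begin{equation}\label{lin}
\Sigma(t)\le C_0+C|t|,
\end{equation}
with constants that do not depend on $\alpha\in\partial D_0$. By Lemma \ref{L4} and \eqref{tang},
\begin{equation}\label{m}
m(t):=\sup_{x\in\partial D_t}M(x)\le C_0e^{C|t|},\qquad \|X'\|_{\infty,\partial D_0}\le C_0e^{C|t|}.
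\end{equation}
In particular, the Lipschitz constant of $X(\cdot,t)$ on $\partial D_0$ is at most $C_0e^{C|t|}$. We deduce the three remaining bounds from \eqref{lin} and \eqref{m}. Set $\bar r=\bar r(t)=(8m(t))^{-1/\gamma}$.

\medskip
\noindent\emph{The normal.} Let $x,y\in\partial D_t$, $d=|x-y|$ and $\eta=|n(x)-n(y)|$. Suppose that $\eta>10md^\gamma$, and put $w=x+d\,(n(x)-n(y))/\eta$. Then
$$
(w-x)\cdot n(x)=\frac{d\eta}2>m|w-x|^{1+\gamma}.
$$
Since $|w-y|\le2d$, we also have
$$
(w-y)\cdot n(y)\le-\frac{d\eta}2+md^{1+\gamma}<-m|w-y|^{1+\gamma}.
$$
By \eqref{petals}, applied at $x$ and at $y$, the point $w$ lies both in $\Omega_t$ and in $D_t$. This is absurd. Therefore $\|n\|_{\gamma,\partial D_t}\le10\,m(t)$.

\medskip
\noindent\emph{The seminorm of $X'$.} Let $x\in\partial D_t$. Use \eqref{Scone}, $|S|\le\Phi$ and \eqref{up} at the point $x+\frac12\bar r\,n(x)$. We get
$$
|S(x)|\le4\log\frac{\diam D_t}{\bar r}+C\le C_0(1+|t|).
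$$
Now let $y\in\partial D_t$ and $d=|x-y|\le c\,\bar r$, with $c$ small. Then $n(x)\cdot n(y)\ge7/8$ by the previous step, and so $x+4d\,n(x)$ belongs to $\mathcal C(x)\cap\mathcal C(y)$. By \eqref{Scone}, $|S(x)-S(y)|\le Cmd^\gamma$. For $d>c\,\bar r$ we use the bound on $|S|$ instead. Altogether
$$
\|S(\cdot,t)\|_{\gamma,\partial D_t}\le C_0(1+|t|)\,m(t).
$$
For $\alpha,\beta\in\partial D_0$ let $\Delta=X'(\alpha,t)-X'(\beta,t)$. By \eqref{tang} and \eqref{m},
$$
|\dot\Delta|\le\sigma|\Delta|+C_0e^{C|t|}|\alpha-\beta|^\gamma .
$$
Gronwall's lemma and \eqref{lin} give $\|X'\|_{\gamma,\partial D_0}\le C_0e^{C|t|}$.

\medskip
\noindent\emph{The bilipschitz constant.} Let $h(t')=X(\beta,t')-X(\alpha,t')$, and let $r_*$ be the infimum of $\bar r(t')$ for $t'$ between $0$ and $t$. Then $r_*\ge c_0e^{-C|t|}$ by \eqref{m}. Whenever $|h(t')|\le r_*$, the right hand side of \eqref{chord} is at most $\sigma+C$. Hence
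$$
|h(t)|\ge\min(|\alpha-\beta|,r_*)\,e^{-\Sigma(t)-C|t|}\ge c_0e^{-C|t|}|\alpha-\beta| .
$$
This bounds $1/b(t)$, and Theorem \ref{T1} is proved. \qed

\section{The skeleton}\label{skel}

In this section $D_0$ is a bounded open set with $|\partial D_0|=0$, and $t\ge0$. On $\Omega_0$ the mapping $X(\cdot,t)$ is smooth and has Jacobian $1$. The monotonicity formula shows that it can bring an exterior particle close to the patch only at a subexponential rate.

\begin{lemma}\label{L7}
Assume that $B=B(\alpha,\delta)\subset\Omega_0$ and that $\Phi(\cdot,0)\le\lambda$ on $B$. Then
$$
\dist(X(\alpha,t),D_t)\ge\delta\,e^{-\sqrt{\lambda t}},\qquad t\ge0 .
$$
\end{lemma}

\begin{proof}
Let $\beta\in B$. Since $\Phi\ge0$, \eqref{mon} and the Cauchy--Schwarz inequality give
$$
\int_0^t|S(X(\beta,t'),t')|\,dt'\le\sqrt{\lambda t}.
$$
So the inverse of the matrix $\nabla X(\beta,t)$ has norm at most $e^{\sqrt{\lambda t}}$. Let $y$ be a point of the complement of $X(B,t)$ nearest to $X(\alpha,t)$. The preimage of the segment from $X(\alpha,t)$ to $y$ is a curve in $B$ which joins $\alpha$ to $\partial B$. Its length is at least $\delta$ and at most $e^{\sqrt{\lambda t}}\,|y-X(\alpha,t)|$. Since $D_t$ lies in the complement of $X(B,t)$, the lemma follows.
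\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} (a)]
Let $\alpha\in\Omega_0$ and $\delta=\frac12\dist(\alpha,D_0)$. By \eqref{crude}, Lemma \ref{L7} applies with a finite $\lambda$. Together with \eqref{tail} it yields
$$
\dist(X_\infty(\alpha),K)\ge\delta\,e^{-\sqrt{\lambda t}}-4|D_0|^{1/2}e^{-t/2},
$$
and the right hand side is positive for large $t$. So $X_\infty(\Omega_0)$ does not meet $K$. On the other hand $X_\infty$ is onto. Indeed, for each $x$ the preimages of $x$ under the mappings $X(\cdot,t)$ are bounded, and $X_\infty$ sends each of their limit points as $t\to\infty$ to $x$. Therefore $X_\infty(\Omega_0)=\C\setminus K$.

Let $U$ be an open disc centered at $X_\infty(\alpha)$ whose closure misses $K$. For large $t$ the set $D_t$ stays at a fixed positive distance from $U$, so each derivative of $v(\cdot,t)$ is $O(e^{-t})$ on $U$. The trajectories which start near $\alpha$ remain in $U$ from some time on. It follows that $X(\cdot,t)\to X_\infty$ in $C^\infty$ near $\alpha$, and that $X_\infty$ has Jacobian $1$ there. By Gronwall's lemma, two distinct trajectories which remain in $U$ have distinct limits. Hence $X_\infty$ is injective on $\Omega_0$, and it is an area preserving diffeomorphism of $\Omega_0$ onto $\C\setminus K$.

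For a continuous function $f$ with compact support,
$$
\int_{\C\setminus K}f=\int_{\Omega_0}f\circ X_\infty=\lim_{t\to\infty}\int_{\Omega_0}f(X(\alpha,t))\,d\alpha=\lim_{t\to\infty}\int_{\Omega_t}f=\int_\C f ,
$$
because $|\overline{D_t}|=e^{-t}|D_0|$. Thus $|K|=0$. In particular each point of $K$ is the limit of a sequence $X_\infty(\alpha_j)$ with $\alpha_j\in\Omega_0$. The $\alpha_j$ are bounded and their limit points cannot be in $\Omega_0$, so they are in $\partial D_0$. This shows that $K=X_\infty(\partial D_0)$.

Assume finally that $D_0$ is a Jordan domain. Then $K$ is a continuous image of a circle, hence a locally connected continuum. Its complement is dense, and it is connected because it is homeomorphic to $\Omega_0$. A simple closed curve in $K$ would have points of $\C\setminus K$ on both of its sides, which is impossible. So $K$ is a dendrite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} (b)]
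By Theorem \ref{T1} and \eqref{tail}, for $\alpha,\beta\in\partial D_0$ and $t\ge0$,
$$
|X_\infty(\alpha)-X_\infty(\beta)|\le C_0\big(e^{\kappa t}|\alpha-\beta|+e^{-t/2}\big).
$$
Optimizing in $t$ we see that $X_\infty$ is H\"older continuous on $\partial D_0$, with exponent $1/(2\kappa+1)$.

Let $0<\delta<1$ and $T=\log(1/\delta)$. We follow the exterior particles up to time $T$ with Lemma \ref{L7}, and after time $T$ with a maximal function.

Let $\beta$ be a point with $\dist(\beta,D_0)\ge\delta$. If $\beta$ is close to $D_0$, apply \eqref{up} at a nearest boundary point. Otherwise apply \eqref{crude}. In both cases $\Phi(\beta,0)\le\frac T2+C_0$. Since $\sqrt{(T/2+C_0)T}\le T/\sqrt2+C_0$, Lemma \ref{L7} gives
\begin{equation}\label{early}
\dist(X(\alpha,T),D_T)\ge c_0\,\delta^{1+1/\sqrt2}\qquad\text{if }\dist(\alpha,D_0)\ge2\delta .
\end{equation}

For later times we use a one-sided estimate for Sobolev fields, as in \cite{CC,BCD}. Let $G_t$ be the cube root of the Hardy--Littlewood maximal function of $|\nabla v(\cdot,t)|^3$. By Morrey's inequality,
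\begin{equation}\label{morrey}
|v(x,t)-v(y,t)|\le C\,G_t(x)\,|x-y|\qquad\text{for all }x,y\in\C .
\end{equation}
The maximal theorem in $L^{4/3}$ and the Calder\'on--Zygmund inequality give
$$
\|G_t\|_4\le C\|\nabla v(\cdot,t)\|_4\le C|D_t|^{1/4}=C_0e^{-t/4}.
$$
Set
$$
F(\alpha)=\int_T^\infty G_t(X(\alpha,t))\,dt,\qquad\alpha\in\Omega_0 .
$$
The flow preserves area on $\Omega_0$, so Minkowski's inequality gives $\|F\|_{L^4(\Omega_0)}\le C_0e^{-T/4}$. Hence $|\{F>1\}|\le C_0\delta$. As $\partial D_0$ is of class $C^1$, the set
$$
W=\{\alpha\in\Omega_0:\ \dist(\alpha,D_0)<2\delta\ \text{ or }\ F(\alpha)>1\}
$$
has area at most $C_0\delta$.

Take $\alpha\in\Omega_0\setminus W$ and $\beta\in\overline{D_0}$. By \eqref{morrey} and \eqref{early},
$$
|X_\infty(\alpha)-X_\infty(\beta)|\ge e^{-CF(\alpha)}\,|X(\alpha,T)-X(\beta,T)|\ge c_0\,\delta^{1+1/\sqrt2}=:\varepsilon .
$$
By part (a), the $\varepsilon$-neighborhood of $K$ is therefore contained in $K\cup X_\infty(W)$, and this set has area $|W|$. Since $(1+1/\sqrt2)^{-1}=2-\sqrt2$, we conclude that
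$$
|\{x:\dist(x,K)<\varepsilon\}|\le C_0\,\delta\le C_0\,\varepsilon^{2-\sqrt2}.
$$
This covers all small $\varepsilon$, and the remaining values in $(0,1)$ only affect the constant.
\end{proof}

\begin{thebibliography}{CMOV}
\small

\bibitem[A]{A} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012), 1413--1418.

\bibitem[BC]{BC} A. L. Bertozzi and P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. 152 (1993), 19--28.

\bibitem[BGLV]{BGLV} A. L. Bertozzi, J. Garnett, T. Laurent and J. Verdera, \emph{The regularity of the boundary of a multidimensional aggregation patch}, SIAM J. Math. Anal. 48 (2016), 3789--3819.

\bibitem[BLL]{BLL} A. L. Bertozzi, T. Laurent and F. L\'eger, \emph{Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions}, Math. Models Methods Appl. Sci. 22 (2012), suppl. 1, 1140005.

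\bibitem[BCD]{BCD} E. Bru\'e, M. Colombo and C. De Lellis, \emph{Positive solutions of transport equations and classical nonuniqueness of characteristic curves}, Arch. Ration. Mech. Anal. 240 (2021), 1055--1090.

\bibitem[CM]{CM} J. C. Cantero and M. Maga\~na, \emph{Persistence of $C^2$ regularity for aggregation patches and a classification for linear transforms of the Newtonian gradient}, arXiv:2611.03258.

\bibitem[CMOV]{CMOV} J. C. Cantero, J. Mateu, J. Orobitg and J. Verdera, \emph{The regularity of the boundary of vortex patches for some non-linear transport equations}, arXiv:2103.05356.

\bibitem[CO]{CO} J. C. Cantero and J. Orobitg, \emph{Skeleton for the one-dimensional aggregation equation}, arXiv:2112.14095.

\bibitem[CC]{CC} L. Caravenna and G. Crippa, \emph{A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation}, arXiv:1812.06817.

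\bibitem[Ch]{Ch} J.-Y. Chemin, \emph{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. (4) 26 (1993), 517--542.

\bibitem[CZ]{CZ} X. Chen and Z. Zhang, \emph{Double exponential growth for the Euler equation on the whole plane}, arXiv:2611.11705.

\bibitem[GP]{GP} B. Gustafsson and M. Putinar, \emph{An exponential transform and regularity of free boundaries in two dimensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 26 (1998), 507--543.

\bibitem[HL]{HL} T. Hmidi and D. Li, \emph{Dynamics of one fold symmetric patches for the aggregation equation and collapse to singular measure}, arXiv:1803.07499.

\bibitem[KL]{KL} A. Kiselev and C. Li, \emph{Global regularity and fast small-scale formation for Euler patch equation in a smooth domain}, Comm. Partial Differential Equations 44 (2019), 279--308.

\bibitem[KS]{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. (2) 180 (2014), 1205--1220.

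\bibitem[MOV]{MOV} J. Mateu, J. Orobitg and J. Verdera, \emph{Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings}, J. Math. Pures Appl. (9) 91 (2009), 402--431.

\bibitem[MV]{MV} M. S. Melnikov and J. Verdera, \emph{A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs}, Internat. Math. Res. Notices 1995, no. 7, 325--331.

\bibitem[Sa]{Sa} L. A. Santal\'o, \emph{Integral geometry and geometric probability}, Addison-Wesley, Reading, 1976.

\bibitem[V]{V} J. Verdera, \emph{The global regularity of vortex patches revisited}, arXiv:2110.00561.

\end{thebibliography}

\end{document}
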